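\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cmp}[1]{\langle #1\rangle}
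\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\polylog}{polylog}

\title{A positivity preserving Newton method that solves complementarity
problems with $M$- and $H$-matrices in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Obstacle problems, optimal stopping and flow diffusion lead to linear
complementarity problems with an $M$-matrix. The known bounds on the number of
Newton steps for this class grow like a power of the dimension $n$ or of the
condition number $\kappa$. We prove that logarithmic factors suffice. First, we
construct a bisection scheme that acts on all coordinates at once and replaces
the constraints by a componentwise power of degree about $\log\kappa$. Second,
we solve the resulting equation by a diagonally shifted Newton iteration that
preserves an enclosure of the solution. For a diagonally dominant matrix, the
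error is reduced from $R$ to $\varepsilon$ by
$O(\log(2\kappa)\log(2R/\varepsilon))$ linear solves, for every $n$. Finally,
the method is extended to all $H$-matrices with positive diagonal. The matrix
need not be symmetric, and the constraints may be replaced by any separable
monotone nonlinearity. The consequences include nearly linear time algorithms
for optimal stopping and stopping games on arbitrary Markov chains, and a flow
diffusion algorithm with nearly linear work and polylogarithmic depth.
\end{abstract}

\section{Introduction}
Complementarity problems with an $M$-matrix have been studied for more than
fifty years \cite{Cha,CPS}. They describe a membrane stretched over an
obstacle, the value of an optimal stopping problem or of an American option
\cite{BL,RW}, the clearing of debts in a financial network \cite{EN}, and the
diffusion of mass in graph clustering \cite{FWY}. In each case one is given
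$M\in\R^{n\times n}$ and $\bb,\bg\in\R^n$, and looks for $\bx$ with
\begin{equation}\label{eq:lcp}
 \bx\ge\bg,\qquad M\bx\ge\bb,\qquad (\bx-\bg)^T(M\bx-\bb)=0 .
\end{equation}
This linear complementarity problem (LCP) is a special case of the inclusion
\begin{equation}\label{eq:main}
 f_i(x_i-)\le(\bb-M\bx)_i\le f_i(x_i+),\qquad i=1,\dots,n,
\end{equation}
where each $f_i:\R\to[-\infty,\infty]$ is nondecreasing and $f_i(t\pm)$ are its
one-sided limits. We obtain \eqref{eq:lcp} by taking $f_i=-\infty$ to the left
of $g_i$ and $f_i=0$ elsewhere. Other choices give two obstacles, an $\ell_1$
penalty, or a semilinear equation. Linear systems with an $M$-matrix can be
solved in nearly linear time \cite{AJSS,CKK}. The basic question is therefore
whether \eqref{eq:lcp} costs substantially more than one linear system.

Many methods are available for \eqref{eq:lcp}. Chandrasekaran's algorithm
\cite{Cha}, the primal-dual active set method \cite{HIK} and policy iteration
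\cite{BMZ} terminate after $O(n)$ linear solves, and policy iteration can need
that many in one space dimension \cite{RW}. Splitting methods \cite{CPS,Bai}
have cheap steps, but their iteration bounds are polynomial in the condition
number. Multigrid methods \cite{GK} use a hierarchy of meshes. Interior point
methods \cite{KMNY} need $O(\sqrt n)$ steps up to logarithmic factors, after a
scaling that makes the problem monotone; see \cite{MVV} for recent work on the
wider class of sufficient matrices. More is known in the symmetric case. Chen,
Peng and Wang \cite{CPW} gave a sequential nearly linear time algorithm for
graph Laplacians, based on combinatorial preconditioners. Vladu \cite{Vla}
lowered the interior point bound to $\widetilde O(n^{1/3})$ steps for symmetric
$M$-matrices, and obtained parallel depth $\widetilde O(n^{1/3})$ for flow
diffusion. The other problem treated in \cite{Vla}, diagonal scaling of an
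$M$-matrix, now has a near-optimal parallel algorithm \cite{LST}. As far as we
know, it has remained open whether polylogarithmically many linear solves
suffice for \eqref{eq:lcp}, and whether the nonsymmetric problem can be solved
in nearly linear time.

In this paper, we answer both questions affirmatively, and we do so for the
general problem \eqref{eq:main}. Let $M$ be strictly diagonally dominant by
rows, with positive diagonal and $m$ nonzero entries, and let $\kappa$ be the
ratio of $\|M\|_\infty$ to the margin of dominance. We reduce the error in the
maximum norm from $R$ to $\varepsilon$ by solving at most
\begin{equation}\label{eq:count}
 6\,\log_2(24\kappa)\,\bigl\lceil\log_{4/3}(R/\varepsilon)\bigr\rceil
\end{equation}
linear systems, each with a matrix $M+D$ where $D$ is diagonal and nonnegative
(Theorem~\ref{thm:main}). The bound involves neither $n$ nor the functions
$f_i$. It gives running time $m\polylog(n\kappa)\log(2R/\varepsilon)$, and for
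symmetric $M$ the same work with polylogarithmic depth
(Corollary~\ref{cor:time}). Theorem~\ref{thm:H} extends the sequential result
to every $H$-matrix with positive diagonal, and so to every nonsingular
$M$-matrix.

Our Newton step resembles the modified Newton--Noda step of Huang and Yang
\cite{HY}, which builds on \cite{Noda,LGL}. They consider eigenproblems whose
nonlinearity is a componentwise cube. The diagonal shift of the Newton matrix
is chosen so that this matrix is a nonsingular $M$-matrix and the step
preserves positivity, and the subproblems need not be solved to the end. We
follow them in using an $M$-matrix to preserve positivity, but
\eqref{eq:main} has no eigenvalue, no smoothness and
in general no energy. We replace $f$ by a componentwise power, of degree about
$\log\kappa$ instead of three. The vectors that we keep nonnegative are the
distances from the solution to the faces of a shrinking box.

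Several other ingredients have precedents. Penalization with maximum norm
estimates is classical \cite{BL}, as are two-sided monotone iterations
\cite[Chapter~13]{OR}. Shrinking a box around the solution is the proximity
scaling of Hochbaum and Shanthikumar \cite{HS}. Newton methods measured in the
maximum norm appear in \cite{CMTV}, where the box-constrained subproblems are
symmetric and are solved with vertex sparsifiers. The two estimates on which
\eqref{eq:count} rests are Theorems~\ref{thm:bisect} and~\ref{thm:pos}.

Section~\ref{sec:pre} fixes the notation and recalls the linear solvers that we
use. Section~\ref{sec:bis} presents the bisection scheme. The shifted Newton
iteration, its positivity preserving property and the complexity bounds are in
section~\ref{sec:newton}. Section~\ref{sec:ext} contains extensions,
section~\ref{sec:app} gives applications, and section~\ref{sec:con} concludes.

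\section{Preliminaries and notations}\label{sec:pre}
The symbol $\|\cdot\|$ stands for the maximum norm and its induced matrix norm,
and $\one$ is the vector of ones. Inequalities, absolute values and maxima of
vectors are taken componentwise. We write $\by^{[q]}=(y_1^q,\dots,y_n^q)^T$,
$f(\bx)=(f_1(x_1),\dots,f_n(x_n))^T$, and
\[
 \clip_a(t)=\max\{-a,\min\{a,t\}\},\qquad t\in[-\infty,\infty].
\]
No $f_i$ is identically $+\infty$ or identically $-\infty$. The algorithms
access $f_i$ only by evaluating it. Running times count arithmetic operations,
comparisons and these evaluations.

\begin{definition}[$M$-matrix and $H$-matrix \cite{BP}]
A matrix with nonpositive off-diagonal entries is a nonsingular $M$-matrix if
it has a nonnegative inverse. The comparison matrix $\cmp M$ has the entries
$|m_{ii}|$ on the diagonal and $-|m_{ij}|$ elsewhere. We call $M$ an $H$-matrix
if $\cmp M$ is a nonsingular $M$-matrix.
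\end{definition}

\begin{definition}[Margin]
The matrix $M$ has margin $\gamma>0$ if
$m_{ii}-\sum_{j\ne i}|m_{ij}|\ge\gamma$ for every $i$.
\end{definition}

Until section~\ref{sec:H}, we assume that $M$ has margin $\gamma$ and that
$\|M\|\le\nu$, and we put $\kappa=\nu/\gamma\ge1$.

\begin{lemma}\label{lem:max}
Let $\bv\in\R^n$ and let $D$ be a nonnegative diagonal matrix.
\begin{enumerate}[(i)]
\item If $v_i=\|\bv\|$, then $(M\bv)_i\ge\gamma\|\bv\|$.
\item $\cmp M+D$ is a nonsingular $M$-matrix, and
$(\cmp M+D)|\bv|\le|(M+D)\bv|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both inequalities follow from the triangle inequality applied to one row. A
strictly diagonally dominant matrix with positive diagonal and nonpositive
off-diagonal entries has a nonnegative inverse \cite[Chapter~6]{BP}.
\end{proof}

\begin{lemma}\label{lem:exist}
Problem \eqref{eq:main} has a unique solution $\bx_*$. If $\bx_0,\bz\in\R^n$
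satisfy $f_i((\bx_0)_i-)\le z_i\le f_i((\bx_0)_i+)$ for all $i$, then
$\|\bx_*-\bx_0\|\le\|\bb-M\bx_0-\bz\|/\gamma$.
\end{lemma}
\begin{proof}
For every real $s$ there is exactly one $t=\phi_i(s)$ with
$f_i(t-)\le s-m_{ii}t\le f_i(t+)$, and $\phi_i$ is Lipschitz with constant
$1/m_{ii}$. The solutions of \eqref{eq:main} are the fixed points of
$x_i\mapsto\phi_i(b_i-\sum_{j\ne i}m_{ij}x_j)$, which is a contraction.

Let $\bv=\bx_*-\bx_0$ and suppose that $v_i=\|\bv\|>0$. Monotonicity gives
$(\bb-M\bx_*)_i\ge z_i$. Hence
$\gamma\|\bv\|\le(M\bv)_i\le(\bb-M\bx_0-\bz)_i$. The case $v_i=-\|\bv\|$ is
symmetric.
\end{proof}

The following published solvers are needed only to convert a number of linear
systems into a running time.

\begin{theorem}[\cite{AJSS,CKK,PS}]\label{thm:solvers}
Let $B\in\R^{n\times n}$ have $m$ nonzero entries, let $\bc\in\R^n$, and let
$0<\tau<1/2$ and $K\ge2$.
\begin{enumerate}[(i)]
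\item Let $B=sI-A$ be a nonsingular $M$-matrix with $A\ge0$, and suppose that
$s\|B^{-1}\|_\infty\le K$ and $s\|B^{-1}\|_1\le K$. A vector $\bv$ with
$\|B\bv-\bc\|_2\le\tau\|\bc\|_2$ can be computed in expected time
$m\polylog(nK/\tau)$.
\item If $B$ is symmetric, positive definite and diagonally dominant, with
spectral condition number at most $K$, then such a vector can be computed with
expected work $m\polylog(nK/\tau)$ and expected depth $\polylog(nK/\tau)$.
\end{enumerate}
\end{theorem}

Part (i) is \cite[Theorem~2]{AJSS}, with the solver of \cite{CKK} as its
subroutine. Part (ii) is the main result of \cite{PS}, after a change of norm.
We have stated both in expected cost, since one can check the residual and
repeat a failed run.

\section{The bisection scheme}\label{sec:bis}
In one dimension, a single value of $f$ tells us on which side of the current
point the solution lies. In this section we show that a single value of each
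$f_i$ is also enough in $n$ dimensions, if the values are combined through a
suitable smooth equation.

Suppose that $\|\bx_*-\bx\|\le\delta$. Define the scaled error and the clipped
residual by
\begin{equation}\label{eq:scaled}
 \be=\frac3\delta(\bx_*-\bx),\qquad
 \br=\clip_{3\nu}\Bigl(\frac3\delta\bigl(\bb-M\bx-f(\bx)\bigr)\Bigr).
\end{equation}
Then $\|\be\|\le3$. The vector $\br$ is computable, and it is finite even when
$f(\bx)$ is not.

\begin{lemma}\label{lem:sign}
We have $\|M\be-\br\|\le6\nu$, and $e_i(M\be-\br)_i\le0$ for every $i$.
\end{lemma}
\begin{proof}
The first claim holds because $\|M\be\|\le3\nu$ and $\|\br\|\le3\nu$. If
$e_i>0$, then $x_i<(\bx_*)_i$, so
$f_i(x_i)\le f_i((\bx_*)_i-)\le(\bb-M\bx_*)_i$. This can be written as
\[
 (M\be)_i\le\frac3\delta\bigl(\bb-M\bx-f(\bx)\bigr)_i .
\]
The map $\clip_{3\nu}$ is nondecreasing and leaves $(M\be)_i$ unchanged.
Therefore $(M\be)_i\le r_i$. If $e_i<0$, all the inequalities are reversed.
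\end{proof}

For an odd integer $q\ge3$, consider the equation
\begin{equation}\label{eq:model}
 M\by+\gamma\by^{[q]}=\br .
\end{equation}
By Lemma~\ref{lem:exist} it has a unique solution $\by_*$. The power term is at
most $\gamma$ in absolute value on $[-1,1]$, and at least $\gamma2^q$ outside
$(-2,2)$. These two facts give the next estimate.

\begin{theorem}\label{thm:bisect}
Let $\be,\br\in\R^n$ satisfy
\begin{equation}\label{eq:hyp}
 \|\be\|\le3,\qquad \|M\be-\br\|\le\gamma2^q,\qquad
 e_i(M\be-\br)_i\le0\quad(i=1,\dots,n).
\end{equation}
Then $\|\be-\by_*\|\le2$. In particular, $\|\by_*\|\le5$.
\end{theorem}
\begin{proof}
Let $\bv=\be-\by_*$ and suppose that $\|\bv\|>2$. Since $q$ is odd,
\eqref{eq:model} and \eqref{eq:hyp} remain true when $\be$, $\br$ and $\by_*$
all change sign. We may therefore assume that $v_i=\|\bv\|$ for some $i$. Put
$t=(\by_*)_i$, so that $t<e_i-2$. By Lemma~\ref{lem:max}(i) and
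\eqref{eq:model},
\begin{equation}\label{eq:contra}
 2\gamma<(M\bv)_i=(M\be-\br)_i+\gamma t^q .
\end{equation}
If $e_i>0$, then $(M\be-\br)_i\le0$ and $t<1$, so the right side is less than
$\gamma$. If $e_i\le0$, then $t<-2$, so the right side is less than
$\gamma2^q-\gamma2^q=0$. Both cases contradict \eqref{eq:contra}.
\end{proof}

By Lemma~\ref{lem:sign}, the vectors in \eqref{eq:scaled} satisfy
\eqref{eq:hyp} as soon as $2^q\ge6\kappa$. An approximation of $\by_*$ with
error $1/4$ then approximates $\be$ with error $9/4$, and this reduces $\delta$
to $3\delta/4$. The resulting scheme is Algorithm~\ref{alg:outer}.

\begin{algorithm}[htbp]
\caption{Bisection scheme for \eqref{eq:main}}\label{alg:outer}
\begin{algorithmic}[1]
\State Input: $\bx_0$ and $R>\varepsilon>0$ with $\|\bx_*-\bx_0\|\le R$.
\State Let $q$ be the least odd integer with $2^q\ge6\kappa$. Set $\delta_0=R$
and $J=\lceil\log_{4/3}(R/\varepsilon)\rceil$.
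\For{$k=0,1,\dots,J-1$}
\State Compute $\br$ from \eqref{eq:scaled} with $\bx=\bx_k$ and
$\delta=\delta_k$.
\State Compute $\by$ with $\|\by-\by_*\|\le1/4$ by Algorithm~\ref{alg:inner}.
\State Set $\bx_{k+1}=\bx_k+\delta_k\by/3$ and $\delta_{k+1}=3\delta_k/4$.
\EndFor
\State \Return $\bx_J$.
\end{algorithmic}
\end{algorithm}

\section{Shifted Newton iteration}\label{sec:newton}
It remains to solve \eqref{eq:model} to a fixed accuracy. The Jacobian is
$M+\gamma q\diag(\by^{[q-1]})$, and its diagonal term changes by a factor
exponential in $q$ across the region where the solution may lie. We therefore
keep a box of radius $w_l$ around the iterate $\by_l$ that is known to contain
$\by_*$. In each coordinate, the diagonal shift is the largest derivative of
the power term on this box. The power term itself is replaced by the mean of
its values at the two endpoints.

\begin{algorithm}[htbp]
\caption{Shifted Newton iteration for \eqref{eq:model}}\label{alg:inner}
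\begin{algorithmic}[1]
\State Set $\by_0=\mathbf 0$ and $w_0=5$.
\For{$l=0,1,\dots,6q-1$}
\State $w_{l+1}=\bigl(1-\frac1{2q}\bigr)w_l$.
\State $D_l=\gamma q\diag\bigl((|\by_l|+w_l\one)^{[q-1]}\bigr)$.
\State $\bc_l=\br-M\by_l-\frac\gamma2\bigl((\by_l+w_l\one)^{[q]}
+(\by_l-w_l\one)^{[q]}\bigr)$.
\State Find $\Delta\by_l$ with
$\|\bc_l-(M+D_l)\Delta\by_l\|\le\gamma w_{l+1}$.
\State $\by_{l+1}=\by_l+\Delta\by_l$.
\EndFor
\State \Return $\by_{6q}$.
\end{algorithmic}
\end{algorithm}

\subsection{Properties of $D_l$}
The largest derivative of $t^q$ on an interval exceeds its mean derivative by a
factor of only $O(q)$, wherever the interval lies. We use this fact in the
following form.

\begin{lemma}\label{lem:scalar}
Let $y\in\R$ and $w>0$, and put $d=q(|y|+w)^{q-1}$ and
\[
 h(t)=dt-(y+t)^q+\tfrac12\bigl((y+w)^q+(y-w)^q\bigr).
\]
Then $|h(t)|\le\bigl(1-\frac1{2q}\bigr)dw$ whenever $|t|\le w$.
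\end{lemma}
\begin{proof}
On $[-w,w]$ we have $h'(t)=d-q(y+t)^{q-1}\ge0$. Moreover,
\[
 h(w)=-h(-w)=dw-\tfrac12\bigl((y+w)^q-(y-w)^q\bigr).
\]
Because $q$ is odd, the difference in the last bracket is an even function of
$y$. It satisfies
\[
 (|y|+w)^q-(|y|-w)^q\ \ge\ (|y|+w)^q-|y|^q\ \ge\ w(|y|+w)^{q-1}=dw/q .
\]
Hence $|h(t)|\le h(w)\le dw-dw/(2q)$.
\end{proof}

\subsection{Properties of $\by_l$}
The shift makes the remainder of the Newton step small relative to $D_l$. The
nonnegative inverse of $\cmp M+D_l$ turns this into a componentwise bound on
the error.

\begin{theorem}[The positivity preserving property]\label{thm:pos}
If $\|\by_*\|\le5$, then the iterates of Algorithm~\ref{alg:inner} satisfy
\begin{equation}\label{eq:enclose}
 w_l\one-|\by_*-\by_l|\ge\mathbf 0,\qquad l=0,1,\dots,6q .
\end{equation}
In particular, $\|\by_*-\by_{6q}\|\le1/4$.
\end{theorem}
\begin{proof}
The claim holds for $l=0$. Assume it for some $l<6q$, and put
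\[
 \bv=\by_*-\by_{l+1},\qquad \bz=\bc_l-(M+D_l)\Delta\by_l .
\]
Using $M\by_*=\br-\gamma\by_*^{[q]}$ and the definition of $\bc_l$, we find
\begin{align*}
 (M+D_l)\bv&=(M+D_l)(\by_*-\by_l)-\bc_l+\bz\\
 &=D_l(\by_*-\by_l)-\gamma\by_*^{[q]}
 +\tfrac\gamma2\bigl((\by_l+w_l\one)^{[q]}+(\by_l-w_l\one)^{[q]}\bigr)+\bz .
\end{align*}
The $i$th component of the last line is $\gamma h(t)+z_i$, where $h$ is the
function of Lemma~\ref{lem:scalar} with $y=(\by_l)_i$ and $w=w_l$, and
$t=(\by_*-\by_l)_i$. Here $|t|\le w_l$ by the induction hypothesis, and
$\gamma d=(D_l)_{ii}$. Lemma~\ref{lem:scalar} and step~6 therefore give
\[
 |(M+D_l)\bv|\le w_{l+1}(D_l+\gamma I)\one\le w_{l+1}(\cmp M+D_l)\one .
\]
Together with Lemma~\ref{lem:max}(ii), this yields
\[
 (\cmp M+D_l)\bigl(w_{l+1}\one-|\bv|\bigr)\ge\mathbf 0 .
\]
Multiplying by the nonnegative matrix $(\cmp M+D_l)^{-1}$ proves
\eqref{eq:enclose} for $l+1$. Finally, $w_{6q}\le5e^{-3}<1/4$.
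\end{proof}

\begin{lemma}\label{lem:size}
In every call made by Algorithm~\ref{alg:outer} with $\|\by_*\|\le5$, we have
\[
 w_l\ge1/6,\qquad \|D_l\|\le\gamma(24\kappa)^4,\qquad
 \|\bc_l\|\le2\gamma(24\kappa)^4 .
\]
\end{lemma}
\begin{proof}
The number $(1-\frac1{2q})^{2q}$ increases with $q$, and $q\ge3$. Hence
$w_l\ge5(5/6)^{18}>1/6$. By Theorem~\ref{thm:pos}, $\|\by_l\|\le10$ and
$\|\by_l\|+w_l\le15$. The minimality of $q$ gives $2^q<24\kappa$. Thus
$\|D_l\|\le\gamma q15^{q-1}\le\gamma16^q\le\gamma(24\kappa)^4$, and
$\|\bc_l\|\le13\nu+\gamma15^q\le2\gamma(24\kappa)^4$.
\end{proof}

\subsection{Convergence and complexity}
The two estimates now combine into the main result.

\begin{theorem}\label{thm:main}
Let $M$ have margin $\gamma$, let $\|M\|\le\kappa\gamma$, and let the $f_i$ be
nondecreasing. The iterates of Algorithm~\ref{alg:outer} satisfy
\[
 \|\bx_k-\bx_*\|\le(3/4)^kR,\qquad k=0,1,\dots,J,
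\]
and so $\|\bx_J-\bx_*\|\le\varepsilon$. The algorithm evaluates each $f_i$
exactly $J=\lceil\log_{4/3}(R/\varepsilon)\rceil$ times. It solves at most
$6J\log_2(24\kappa)$ linear systems with matrices $M+D$, where $D$ is diagonal
and $0\le D\le\gamma(24\kappa)^4I$. For each of them, a relative residual of
$(24\kappa)^{-4}/12$ in the maximum norm is sufficient.
\end{theorem}
\begin{proof}
Suppose that $\|\bx_k-\bx_*\|\le\delta_k$, and define $\be$ and $\br$ by
\eqref{eq:scaled}. Since $6\nu\le\gamma2^q$, Lemma~\ref{lem:sign} gives
\eqref{eq:hyp}. By Theorem~\ref{thm:bisect}, $\|\be-\by_*\|\le2$ and
$\|\by_*\|\le5$. By Theorem~\ref{thm:pos}, the vector $\by$ in step~5 satisfies
$\|\by_*-\by\|\le1/4$. Consequently,
\[
 \|\bx_*-\bx_{k+1}\|=\frac{\delta_k}3\|\be-\by\|
 \le\frac{\delta_k}3\cdot\frac94=\delta_{k+1}.
\]
Each value of $k$ uses $6q<6\log_2(24\kappa)$ linear systems. The bounds on $D$
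and on the residual follow from Lemma~\ref{lem:size}.
\end{proof}

\begin{corollary}\label{cor:time}
In the setting of Theorem~\ref{thm:main}, let $M$ have $m$ nonzero entries and
put $L=\log(2R/\varepsilon)$. A vector within $\varepsilon$ of $\bx_*$ can be
computed
\begin{enumerate}[(i)]
\item in expected time $m\polylog(2n\kappa)\,L$;
\item for symmetric $M$, with expected work $m\polylog(2n\kappa)\,L$ and
expected depth $\polylog(2n\kappa)\,L$;
\item deterministically, with work $n^3\polylog(2n\kappa)\,L$ and depth
$\polylog(2n\kappa)\,L$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apart from its linear system, a Newton step takes work $O(m+nq)$ and depth
$O(\log n+q)$. Each matrix $B=M+D$ has margin $\gamma$ and norm
$\gamma(2\kappa)^{O(1)}$. Passing from the Euclidean norm to the maximum norm
costs a factor $\sqrt n$ in the tolerance.

(i) We use Gremban's doubling \cite{Gre}. Write $B=B_1+B_2$, where $B_2$
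consists of the positive off-diagonal entries, and form
\[
 \widehat B=\begin{bmatrix}B_1&-B_2\\-B_2&B_1\end{bmatrix}.
\]
This is an $M$-matrix with margin $\gamma$. Thus
$\|\widehat B^{-1}\|_\infty\le1/\gamma$ and
$\|\widehat B^{-1}\|_1\le2n/\gamma$, and Theorem~\ref{thm:solvers}(i) applies.
If $(\bv,\bv')$ approximately solves the system with matrix $\widehat B$ and
right side $(\bc,-\bc)$, then $(\bv-\bv')/2$ solves the system with matrix $B$
and right side $\bc$, with no larger residual in the maximum norm.

(ii) The eigenvalues of $B$ lie in $[\gamma,\|B\|]$, so
Theorem~\ref{thm:solvers}(ii) applies.

(iii) Let $C=I-B/\|B\|$, so that $\|C\|\le1-\gamma/\|B\|$. The vector
$\|B\|^{-1}\prod_{j<s}(I+C^{2^j})\bc$ has residual $C^{2^s}\bc$. Hence
$s=O(\log2\kappa)$ matrix squarings suffice.
\end{proof}

\begin{remark}
For the LCP \eqref{eq:lcp}, Lemma~\ref{lem:exist} allows the choice $\bx_0=\bg$
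and $R=\|\max\{\bb-M\bg,\mathbf 0\}\|/\gamma$. The obstacle enters the
algorithm only through the tests $(\bx_k)_i<g_i$. The output can be made to
satisfy $\bx\ge\bg$ by taking $\max\{\bx_J,\bg\}$, which does not increase the
error.
\end{remark}

\section{Extensions}\label{sec:ext}
\subsection{The strategy for choosing $q$}
For a discretized differential operator, $\kappa$ grows as the mesh is refined,
while $\bb-M\bx_*$ often stays bounded. In that case $q$ can be chosen without
reference to $\|M\|$.

\begin{theorem}\label{thm:mesh}
Let $M$ have margin $\gamma$, and let a bound $K\ge\|\bb-M\bx_*\|$ be given. In
Algorithm~\ref{alg:outer}, take the least odd $q\ge3$ with
$2^q\ge6K/(\gamma\varepsilon)$, and use
\[
 \br=\frac3{\delta_k}\bigl(\bb-M\bx_k-\clip_K(f(\bx_k))\bigr).
\]
Then $\|\bx_J-\bx_*\|\le\varepsilon$, and the number of linear systems is
$O\bigl(\log(2+K/(\gamma\varepsilon))\log(2R/\varepsilon)\bigr)$.
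\end{theorem}
\begin{proof}
Suppose that $\|\bx_k-\bx_*\|\le\delta_k$ with $k<J$, and put
$\bz=\bb-M\bx_*$. Then
\[
 M\be-\br=\frac3{\delta_k}\bigl(\clip_K(f(\bx_k))-\bz\bigr).
\]
Since $\delta_k>\varepsilon$, its norm is at most
$6K/\varepsilon\le\gamma2^q$. If $e_i>0$, then $f_i((\bx_k)_i)\le z_i$, and
this remains true after clipping because $|z_i|\le K$. The case $e_i<0$ is
symmetric. Thus \eqref{eq:hyp} holds. Theorems~\ref{thm:bisect}
and~\ref{thm:pos} do not involve $\nu$, so the induction in the proof of
Theorem~\ref{thm:main} is unchanged.
\end{proof}

\subsection{General $M$-matrices and $H$-matrices}\label{sec:H}
Diagonal dominance can be created by a scaling. As in the Noda iteration
\cite{Noda}, the scaling vector comes from one inverse iteration step applied
to a positive vector.

\begin{theorem}\label{thm:H}
Let $M$ be an $H$-matrix with positive diagonal and $m$ nonzero entries.
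Suppose that $\|M\|\le\nu$ and $\|\cmp M^{-1}\|\le1/\gamma$, and put
$\kappa=\nu/\gamma$. Then \eqref{eq:main} has a unique solution $\bx_*$. Given
$\bx_0$ with $\|\bx_0-\bx_*\|\le R$ and $0<\varepsilon<R$, a vector within
$\varepsilon$ of $\bx_*$ is obtained from one linear system with matrix
$\cmp M$ and
\[
 O\bigl(\log(2\kappa)\log(2\kappa R/\varepsilon)\bigr)
\]
linear systems with matrices $M+D$, where $D\ge0$ is diagonal. The expected
running time is $m\polylog(2n\kappa)\log(2R/\varepsilon)$.
\end{theorem}
\begin{proof}
Compute $\bp$ with $\|\cmp M\bp-\gamma\one\|\le\gamma/2$. Since
$\cmp M^{-1}\ge0$, we have $\mathbf 0<\bp\le\frac32\one$. Also
$m_{ii}p_i\ge(\cmp M\bp)_i\ge\gamma/2$, so $p_i\ge1/(2\kappa)$.

Let $P=\diag(\bp)$ and substitute $\bx=P\bx'$. Problem \eqref{eq:main} becomes
a problem of the same form, with matrix $MP$ and functions $t\mapsto f_i(p_it)$.
The matrix $MP$ has margin $\gamma/2$ and norm at most $3\nu/2$, so
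Lemma~\ref{lem:exist} gives existence and uniqueness. Apply
Theorem~\ref{thm:main} with condition bound $3\kappa$, initial radius
$2\kappa R$ and accuracy $2\varepsilon/3$. Because $MP+D=(M+DP^{-1})P$, the
linear systems have the stated form. The running time follows from
Theorem~\ref{thm:solvers}(i) for the computation of $\bp$, and from
Corollary~\ref{cor:time}(i) for the rest.
\end{proof}

\subsection{Dependence on the accuracy}
Corollary~\ref{cor:time}(iii) gives polylogarithmic depth when $\kappa$ and
$R/\varepsilon$ are polynomial in $n$. Unless $\mathrm P=\mathrm{NC}$, this
cannot be extended to exact solutions. The proof uses the standard device of
representing each wire of a circuit by two variables.

\begin{proposition}\label{prop:hard}
Approximating the solution of \eqref{eq:lcp} within $2^{-5n}/3$ is
$\mathrm P$-hard, even for $M=I-W$ with $W\ge0$ and $\|W\|\le1/2$.
\end{proposition}
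\begin{proof}
We reduce from the circuit value problem \cite{Lad}. Take a circuit of NAND
gates and constant inputs, with nodes $1,\dots,N$ in topological order, and let
$a_j=32^{-j}$. For an input $j$ with value $\sigma$, prescribe
$x_{j,\sigma}=a_j$ and $x_{j,1-\sigma}=0$. For a gate $j$ with inputs $k,l<j$,
and for $\alpha,\beta,\sigma\in\{0,1\}$, set
\[
 u_{j,\alpha\beta}=\max\Bigl\{0,\ \frac{8a_j}{a_k}x_{k,\alpha}
 +\frac{8a_j}{a_l}x_{l,\beta}-8a_j\Bigr\},\qquad
 x_{j,\sigma}=\frac18\sum_{\mathrm{NAND}(\alpha,\beta)=\sigma}u_{j,\alpha\beta}.
\]
All variables are nonnegative, so these equations have the form
$\bx=\max\{\mathbf 0,W\bx+\bb\}$ with $W\ge0$ and $\|W\|\le1/2$. This is
\eqref{eq:lcp} with $\bg=\mathbf 0$ and $n\ge N$. By induction,
$x_{j,\sigma}=a_j$ if node $j$ has value $\sigma$, and $x_{j,\sigma}=0$
otherwise. An error of at most $a_N/3$ therefore determines the output.
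\end{proof}

\section{Applications}\label{sec:app}
This section translates the preceding bounds to specific problems. The results
are theoretical, and we report no numerical experiments.

\subsection{Application in optimal stopping}
\begin{example}
Let $Q$ be any stochastic matrix with $m\ge n$ nonzero entries, and let
$0<\beta<1$. With running reward $\bc$ and terminal reward $\bg$, the value of
the optimal stopping problem satisfies
\[
 \bv=\max\{\bg,\ \bc+\beta Q\bv\}.
\]
This is \eqref{eq:lcp} with $M=I-\beta Q$, margin $1-\beta$ and
$\kappa\le2/(1-\beta)$. We may take $\bx_0=\mathbf 0$ and
$R=\|\bg\|+\|\bc\|/(1-\beta)$. Corollary~\ref{cor:time} gives $\bx$ with
$\|\bx-\bv\|\le\varepsilon$ in expected time
\[
 m\polylog\Bigl(\frac{2n}{1-\beta}\Bigr)\log\frac{2R}\varepsilon .
\]
The chain need not be reversible. Stopping on
$S=\{i:x_i\le g_i+\varepsilon\}$ loses at most $2\varepsilon$, because
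$\bv\le\bg+2\varepsilon\one$ on $S$ and $\bv=\bc+\beta Q\bv$ outside $S$.
\end{example}

The same bound holds for the value of a zero-sum stopping game, in which an
opponent may stop at a cost $\bar\bg\ge\bg$. It suffices to put $f_i=+\infty$
to the right of $\bar g_i$.

The Gittins index of a given state $i$ \cite{GGW} can also be computed in
nearly linear time. Let $\bv^\lambda$ be the value for $\bg=\mathbf 0$ and
running reward $\bc-\lambda\one$. The index is the zero of
$\lambda\mapsto c_i-\lambda+\beta(Q\bv^\lambda)_i$ in
$[-\|\bc\|,\|\bc\|]$. This function decreases with slope at most $-1$.
Bisection with values accurate to $\varepsilon$ thus locates the index within
$2\varepsilon$.

\subsection{Application in networks}
\begin{example}
The $\ell_2$ flow diffusion problem \cite{FWY,CPW}, in its dual form, is to
minimize $F(\bx)=\frac12\bx^TA\bx-\bb^T\bx$ over $\bx\ge\mathbf 0$, where $A$
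is a graph Laplacian. Suppose that some minimizer $\bar\bx$ has
$\|\bar\bx\|\le R$. Let $\gamma=\varepsilon/(nR^2)$, and let $\bx_*$ solve
\eqref{eq:lcp} with $M=A+\gamma I$ and $\bg=\mathbf 0$. Then
\[
 F(\bar\bx)\le F(\bx_*)\le F(\bar\bx)
 +\tfrac\gamma2\bigl(\|\bar\bx\|_2^2-\|\bx_*\|_2^2\bigr).
\]
Hence $\|\bx_*\|\le\sqrt nR$ and $F(\bx_*)\le F(\bar\bx)+\varepsilon/2$. If
$\|A\|$, $\|\bb\|$, $R$ and $1/\varepsilon$ are polynomial in $n$, an inverse
polynomial error in $\bx_*$ changes $F$ by at most $\varepsilon/2$. By
Corollary~\ref{cor:time}(ii), an $\varepsilon$-optimal point is then found with
work $m\polylog n$ and depth $\polylog n$. The bounds in \cite{Vla} are
$\widetilde O(mn^{1/3})$ and $\widetilde O(n^{1/3})$.
\end{example}

\begin{example}
In the Eisenberg--Noe model \cite{EN}, the clearing payments satisfy
$\bx=\min\{\bar\bx,\Pi^T\bx+\bb\}$. Here $\bar\bx$ lists the obligations,
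$\bb\ge\mathbf 0$ the outside assets, and $\Pi\ge0$ the relative liabilities.
Suppose that each firm owes a fraction at least $\eta>0$ of its debt outside
the network. Then $M=I-\Pi^T$ is an $M$-matrix with $\|M\|\le n+1$ and
$\|M^{-1}\|\le n/\eta$. By Theorem~\ref{thm:H}, the payments are found within
$\varepsilon$ in expected time
$m\polylog(2n/\eta)\log(2\|\bar\bx\|/\varepsilon)$.
\end{example}

\subsection{Application in obstacle problems}
\begin{example}
Let $M$ be the standard finite difference matrix of $-\Delta$ on a uniform grid
in $\R^d$, with zero Dirichlet data. Assume that all nodes $\xi$, including the
boundary nodes, satisfy $\|\xi\|_2\le a$. Let $\bb$ and $\bg$ be the nodal
values of a bounded load and of an obstacle in $C^2(\R^d)$ that is nonpositive
at the boundary nodes.

The values $\bp$ of $1+(a^2-\|\xi\|_2^2)/(2d)$ satisfy $M\bp\ge\one$. Hence
$M\diag(\bp)$ has margin $1$, and $\one\le\bp\le(1+a^2/(2d))\one$. By
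Lemma~\ref{lem:max}(i), the scaled solution $\diag(\bp)^{-1}\bx_*$ has norm at
most $\|\bg\|+\|\bb\|$. At a contact node, $\bx_*\ge\bg$ and the signs of the
entries of $M$ give
\[
 0\le(M\bx_*-\bb)_i\le(M\bg-\bb)_i ,
\]
and the right side is bounded above independently of the mesh size. At the
other nodes, $(M\bx_*-\bb)_i=0$. Theorem~\ref{thm:mesh} therefore solves the
discrete obstacle problem to accuracy $\varepsilon<1/2$ with
$O(\log^2(1/\varepsilon))$ linear solves, uniformly in the mesh size. No
assumption is made on the contact set or on strict complementarity.
\end{example}

\section{Conclusion}\label{sec:con}
We have shown that complementarity problems with $M$- and $H$-matrices, and
more generally the inclusions \eqref{eq:main}, reduce to polylogarithmically
many linear systems with the same sparsity pattern. The reduction is
deterministic. It combines a bisection step, which needs one value of each
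$f_i$, with a shifted Newton iteration that preserves an enclosure. With
existing linear solvers it gives nearly linear running time without any
symmetry assumption, and it gives nearly linear work with polylogarithmic depth
for symmetric diagonally dominant matrices.

Some questions remain. Our bounds depend on $\log\kappa$, so they are not
strongly polynomial, and we do not know whether this factor can be replaced by
a power of $\log n$. The proof uses the separability of $f$ and does not cover
general Markov decision processes. The constants have not been optimized, and
the practical performance of the method has yet to be tested.

\end{document}
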